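# Euler class groups of Noetherian rings are Milnor–Witt cohomology groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a commutative Noetherian ring of dimension $n\ge2$ with infinite residue fields. We prove that the Bhatwadekar–Sridharan Euler class group $E^n(R)$ is isomorphic to Schlichting's obstruction group $H^n_{\rm Zar}(\operatorname{Spec}R,\mathcal K^{MW}_n)$. This answers a question of Asok and Fasel. We also identify van der Kallen's group of unimodular rows with a cohomology group, prove Bloch's formula for zero-cycles on singular affine varieties over any infinite field, and define Euler classes in $E^n(R)$ in every characteristic.

## 1. Introduction

Throughout, $R$ is a commutative Noetherian ring **all of whose residue fields are infinite**, and $X=\operatorname{Spec}R$. Cohomology is Zariski cohomology. We write $\mathcal K_m$ and $\mathcal K_m^M$ for the sheaves associated with Milnor–Witt and Milnor $K$-theory.

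### The problem and previous results

Let $\dim R=n\geq 2$. Two groups carry an obstruction to splitting a free summand off an oriented projective module of rank $n$.

The first is the Euler class group $E^n(R)$ of Nori and Bhatwadekar–Sridharan, defined by generators and relations. The obstruction was constructed for smooth algebras over infinite perfect fields [BS1] and for rings containing $\mathbb Q$ [BS2]. The second is Schlichting's group $H^n(X,\mathcal K_n)$ [Sch, Thm. 1.7].

Schlichting notes that the relation between the two theories is unclear. Asok and Fasel [AF, Remark 2] ask whether the two groups can be compared for Noetherian rings with infinite residue fields. The best previous results that I know are these.

* For **smooth** $X$ over an infinite field of characteristic $\ne2$, Asok and Fasel prove $E^n(R)\cong H^n(X,\mathcal K_n)$. They also identify the weak Euler class group $E_0^n(R)$ with $CH_0(X)$. See [AF], and [D] for refinements.
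* For **smooth** $X$ over a perfect field of characteristic $\neq2$, Fasel [F], extending work of Morel, identifies $\mathrm{Um}_{n+1}(R)/E_{n+1}(R)$ with a cohomology group.
* For singular affine varieties, Bloch's formula for the Levine–Weibel Chow group is known for **surfaces** [L1, BKS, GKR] and over **algebraically closed fields** [GK]. Over algebraically closed fields Krishna [Kr] identifies this Chow group with $E^n_0(R)$. Over any infinite field, Levine [L2] shows that the kernel of its cycle map to $K_0$ is killed by $(n-1)!$.

### Results

Let $\dim R=n\ge2$. We do not assume that $R$ is regular, reduced or excellent, or that it contains a field.

**Theorem A.** *There is an isomorphism $\theta:E^n(R)\to H^n(X,\mathcal K_n)$, given by the local symbols of Section 3.*

**Theorem B.** *Sending a row $(a_1,\dots,a_{n+1})$ to the Čech class of $[a_1]\cdots[a_{n+1}]$ gives an isomorphism of groups*
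$$\mathrm{Um}_{n+1}(R)/E_{n+1}(R)\cong H^n(X,\mathcal K_{n+1}).$$

**Theorem C.** (a) *The map $\theta$ induces an isomorphism $E_0^n(R)\cong H^n(X,\mathcal K_n^M)$.*

(b) *Suppose $X$ is reduced, equidimensional and of finite type over an infinite field. Let $\Sigma\subset X$ be closed, of dimension $<n$, with $X\setminus\Sigma$ regular. Then the Levine–Weibel Chow group satisfies Bloch's formula*
$$CH_0(X,\Sigma)\cong H^n(X,\mathcal K_n^M).$$

**Theorem D.** *Let $P$ be an oriented projective module of rank $n$. The class in $E^n(R)$ of the zero scheme of a generic section of $P^*$ does not depend on the section. It vanishes if and only if $P$ has a free summand of rank one.*

Theorem A answers the question of Asok and Fasel for the whole class of rings they consider, in dimension at least two. We do not treat finite residue fields or twists by line bundles. Nor do we prove that $\theta$ carries the class of Theorem D to Schlichting's class of $P$, although the two vanish together.

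### Method

The main argument resembles van der Kallen's method in [vdK3]. He studies rows instead of the Euler class group. He joins arbitrary rows by elementary paths to a path connected set of good rows, on which the answer is known, and extrapolates from there.

We study rows in all homotopical degrees. Elementary paths, homotopies between them, and so on, form a space of rows (Section 5). Our good rows are those with a unit entry. Over a local ring, the good rows of length $m$ form an $(m-2)$-connected space, and elementary paths impose the Milnor–Witt relations on its next homotopy group. This lets us extrapolate from cohomology classes to actual rows (Section 6), which gives injectivity. Surjectivity comes from moving symbols into general position (Section 4). Theorem D uses van der Kallen's method: we connect generic sections by steps that preserve the class.

## 2. Preliminaries

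### General position and Euler class groups

We use prime avoidance in the following form. If an ideal $\mathfrak a$ lies in none of finitely many primes, then every coset of $\mathfrak a$ has an element outside all of them.

**Lemma 2.1.** *Let $\mathfrak a\subset R$ be an ideal, $a_1,\dots,a_q\in R$, and $W_1,\dots,W_k\subset X$ closed. After adding suitable elements of $\mathfrak a$ to the $a_i$, every point of $W_j\cap V(a_1,\dots,a_q)\setminus V(\mathfrak a)$ has height at least $q$ in $W_j$.*

*Proof.* Successively move $a_i$ off those generic points of the sets $W_j\cap V(a_1,\dots,a_{i-1})$ that lie outside $V(\mathfrak a)$. ∎

Let $\dim R=n\ge 2$. A *pair* $(J,\omega)$ consists of an ideal $J$ of height $n$ and a surjection $\omega:(R/J)^n\to J/J^2$, taken up to $SL_n(R/J)$. It is a *complete intersection* if $\omega$ lifts to a surjection $R^n\to J$. This is well defined, because elements of $SL_n(R/J)=E_n(R/J)$ lift to $E_n(R)$.

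Identify a pair with the sum of its primary components, and let $J=R$ represent zero. The group $E^n(R)$ is the free abelian group on primary pairs, modulo complete intersections [BS2]. The group $E_0^n(R)$ is its quotient by all relations $(J,\omega)=(J,\omega')$.

The following moving lemma is standard.

**Lemma 2.2.** *Let $W\subset X$ be closed of dimension $<n$. Every integer combination of pairs is congruent, modulo complete intersections, to a single pair supported outside $W$. If the given pairs are supported outside $W$, only complete intersections supported outside $W$ are needed.*

*Proof.* Given $(J,\omega)$, lift $\omega$ to $a_1,\dots,a_n\in J$. Apply Lemma 2.1 with $\mathfrak a=J^2$ to the sets $X$ and $W$. By Nakayama's lemma the $a_i$ generate $J$ near $V(J)$. So they define a complete intersection $(J,\omega)+(J',\omega')$ with $V(J')$ disjoint from $V(J)\cup W$.

We may enlarge $W$ by finitely many closed points. Applying the construction once or twice to each term therefore makes all coefficients $+1$ and all supports disjoint. ∎

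### Milnor–Witt identities

The graded ring $K_*^{MW}(A)$ has generators $[a]$, $a\in A^*$, of degree $1$, and a central generator $\eta$ of degree $-1$. The relations are
$$[a][1-a]=0,\qquad [ab]=[a]+[b]+\eta[a][b],\qquad \eta(2+\eta[-1])=0,$$
the first for $a,1-a\in A^*$. The quotient by $\eta$ is $K_*^M(A)$.

Put $\langle a\rangle=1+\eta[a]$ and $\epsilon=-\langle-1\rangle$. Let $A$ be local with infinite residue field. Then $\langle a\rangle$ is central and multiplicative in $a$, and
$$[ab]=[a]+\langle a\rangle[b],\quad [a][b]=\epsilon[b][a],\quad \langle a^2\rangle=1,\quad \langle-a\rangle[a]=[a]. \tag{2.1}$$
See [Mo, §3.1], [Sch, §4] and [GSZ]. Also $\langle1-a\rangle[a]=[a]$ when $1-a$ is a unit. The group $K_0^{MW}(A)$ is generated by the $\langle a\rangle$. For $m\geq1$ the group $K_m^{MW}(A)$ is generated by the symbols $[a_1]\cdots[a_m]$.

We need Schlichting's presentation [Sch, Thm. 1.6]. Let $I\subset\mathbb Z[A^*]$ be the augmentation ideal, and write $[a]$ also for $\langle a\rangle-1\in I$.

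> **(S)** In degrees $\geq2$, $K_*^{MW}(A)$ agrees with the tensor algebra of $I$ over $\mathbb Z[A^*]$, modulo the two-sided ideal generated by the elements $[a]\otimes[1-a]$.

The next lemma constructs a version of the Dennis–Stein symbol.

**Lemma 2.3.** *Let $Y$ be a scheme with infinite residue fields. Let $f,t\in\mathcal O(Y)$, and suppose $h=1-ft$ is a unit. Then the section $[f][h]$ of $\mathcal K_2$ extends from $D(f)$ to $Y$. Where $g=1-f$ and $v=1-t$ are units, the extension is*
$$\Phi=\langle v\rangle([v]-[h])([g]-[h]).$$

*Proof.* The sets $D(f)$, $D(t)$, $D(gv)$ cover $Y$. We check on stalks that the sections $[f][h]$, $-\langle t\rangle[t][h]$, $\Phi$ on these sets agree on overlaps.

The first two agree because $0=[tf][h]=[t][h]+\langle t\rangle[f][h]$.

If $x+y=h$ with $x,y$ units, then $([x]-[h])([y]-[h])=[x/h][y/h]=0$. Apply this to $fv+g=h$. Using $[fv]=[v]+\langle v\rangle[f]$ and $[f][g]=0$, we get $[f][h]=\Phi$ on $D(fgv)$.

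Exchanging $f$ and $t$ gives, on $D(tgv)$,
$$-\langle t\rangle[t][h]=\langle-tg\rangle([v]-[h])([g]-[h]).$$
Put $x=v/h$. Then $1-x=tg/h$ and $[v]-[h]=\langle h\rangle[x]$. From $\langle1-x\rangle[x]=\langle-x\rangle[x]$ we get $\langle-tg\rangle[x]=\langle v\rangle[x]$. So the displayed expression equals $\Phi$. ∎

**Lemma 2.4.** *Let $(A,\mathfrak m)$ be local with infinite residue field. Let $a_1,\dots,a_l\in A$ and $u_1,\dots,u_l\in1+a_1\cdots a_l\mathfrak m$. On $D(a_1\cdots a_l)$, the section*
$$[u_1a_1]\cdots[u_la_l]-[a_1]\cdots[a_l]$$
*is the restriction of an element of $K_l^{MW}(A)$.*

*Proof.* For an ideal $\mathfrak a\subset\mathfrak m$, let $K(\mathfrak a)$ be the ideal of $K_*^{MW}(A)$ generated by the $[u]$ with $u\in1+\mathfrak a$. After restriction to $D(a)$ we have $[a]K(a\mathfrak a)\subset K(\mathfrak a)$. This is clear if $a$ is a unit, and follows from the formula for $\Phi$ if $a\in\mathfrak m$.

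Expand the difference using $[u_ia_i]=[a_i]+[u_i]+\eta[u_i][a_i]$. Every term contains some $[u_i]\in K(a_1\cdots a_l\mathfrak m)$, and contains each $[a_j]$ at most once. Absorb the factors $[a_j]$ one at a time. ∎

## 3. Symbols of rows

In this section schemes are Noetherian with infinite residue fields. A sign $\pm$ depends only on the lengths of the rows involved.

Let $f=(f_1,\dots,f_q)$ be functions on $Y$. The tensor product $L(f)$ of the complexes $\mathbb Z_{D(f_i)}\to\mathbb Z_Y$ is a resolution of $\mathbb Z_{V(f)}$. Its top term is $\mathbb Z_{D(f_1\cdots f_q)}$. So the section $[f_1]\cdots[f_q]$ defines a class
$$\kappa(f)\in H^q_{V(f)}(Y,\mathcal K_q).$$
Up to sign it is the cup product of the boundaries $\kappa(f_i)$ of the sections $[f_i]$. For $q=0$ we set $\kappa=1$.

If $a$ is a row of length $m\ge2$ with $V(a)=\emptyset$, we call $a$ unimodular. The positive-degree part of $L(a)$ is then the Čech resolution of $\mathbb Z_Y$, and the same section defines a class
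$$\gamma(a)\in H^{m-1}(Y,\mathcal K_m).$$

Permuting entries multiplies $\kappa$ and $\gamma$ by a unit $\pm\epsilon^j$ that depends only on the permutation. For $q\geq2$ the definitions give
$$\kappa(f)=\pm\,\partial\gamma(f|_{Y\setminus V(f)}). \tag{3.1}$$
We also have
$$\gamma(a)=\pm\text{ the image of }\kappa(a_1,\dots,a_{m-1})[a_m]\text{ in }H^{m-1}(Y,\mathcal K_m). \tag{3.2}$$
Here the product is formed, by excision, on any neighbourhood of $V=V(a_1,\dots,a_{m-1})$ inside $D(a_m)$. To see (3.2), project the Čech resolution onto the terms involving the index $m$. This is a map of resolutions lifting $\mathbb Z_Y\to\mathbb Z_V$.

**Lemma 3.1.** (a) *The classes $\gamma$ and $\kappa$ are invariant under elementary transformations of rows.*

(b) *Let $(A,\mathfrak m)$ be local and $f_1,\dots,f_q\in\mathfrak m$. Then $\kappa(fg)=\langle\det g\rangle\kappa(f)$ for $g\in GL_q(A)$, and $\kappa(f)[u]=0$ for $u\in1+(f)$.*

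*Proof.* By Lemma 2.3, $\kappa(f)[h]=0$ whenever $h$ is a unit congruent to $1$ modulo one of the $f_i$.

(a) By symmetry and (3.1), it suffices to treat $\gamma$ and the move $a_m\mapsto a_m+ra_i$. Near $V$ we have $a_m+ra_i=a_mh$, where $h=1+(r/a_m)a_i$ is a unit. Now use (3.2) and $[a_mh]=[a_m]+\langle a_m\rangle[h]$.

(b) For a unit $w$, the identity $[wf_1]=[w]+\langle w\rangle[f_1]$ gives $\kappa(wf_1)=\langle w\rangle\kappa(f_1)$. With (a) and $SL_q(A)=E_q(A)$, this proves the first formula. The second holds because $u$ is a product of elements of the groups $1+f_iA$. ∎

### Residues

For $y\in Y$, write $H^i_y$ for the cohomology of $\operatorname{Spec}\mathcal O_y$ with support in the closed point. Write $U_y$ for the punctured spectrum. If $y$ has height $q$, a system of parameters $f$ of $\mathcal O_y$ gives a class $\kappa_y(f)\in H_y^q(\mathcal K_q)$.

We have $H^i_y=0$ for $i>\operatorname{ht}y$. So for $\dim Y\le q$ and any abelian sheaf $\mathcal F$, the coniveau spectral sequence gives an exact sequence
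$$\bigoplus_{\operatorname{ht}p=q-1}H_p^{q-1}(\mathcal F)\xrightarrow{(\partial_{p,y})}\bigoplus_{\operatorname{ht}y=q}H_y^q(\mathcal F)\to H^q(Y,\mathcal F)\to0. \tag{3.3}$$
Here $\partial_{p,y}$ is the composite $H_p^{q-1}\to H^{q-1}(U_y)\to H^q_y$ if $p\in U_y$, and is zero otherwise.

Let $y$ have height $q$. Let $f=(f_1,\dots,f_{q-1})$ generate an ideal of height $q-1$ in $\mathcal O_y$, and let $\beta\in K_*^{MW}(\mathcal O_y)$. Summing over the minimal primes $p$ of $(f)$, we have
$$\sum_p\partial_{p,y}\big(\kappa_p(f)\beta\big)=0,\qquad \sum_p\partial_{p,y}\big(\kappa_p(f)[g]\beta\big)=\pm\kappa_y(f,g)\beta, \tag{3.4}$$
the latter whenever $(f,g)$ is a system of parameters. The first formula holds because $\kappa(f)\beta$ is defined on all of $\operatorname{Spec}\mathcal O_y$. The second is the compatibility of boundary maps with cup products.

### The map $\theta$

Let $\dim R=n\geq 2$. Given a pair $(J,\omega)$, lift $\omega$ to a row $a$ with entries in $J$, and put
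$$\theta(J,\omega)=\sum_{y\in V(J)}\kappa_y(a)\in H^n(X,\mathcal K_n).$$
At $y$, two choices of $a$ differ by an invertible matrix with determinant in $1+JR_y$. By Lemma 3.1(b) they give the same class.

If $a$ generates $J$, the sum is the image of the global class $\kappa(a)$. This image is zero by (3.1). So $\theta$ is a homomorphism on $E^n(R)$.

## 4. Generators of top cohomology

In this section $\dim R$ is arbitrary. The approximation argument is in the spirit of Kato and Saito [KS], but it needs no regular points.

**Proposition 4.1.** *Let $Y\subset\operatorname{Spec}R$ be open of dimension $\le q$, and let $m\ge q$. Then $H^q(Y,\mathcal K_m)$ is generated by the classes $\kappa_y(f)\beta$, where $y\in Y$ has height $q$, $f$ is a system of parameters at $y$, and $\beta\in K^{MW}_{m-q}(R_y)$.*

*Proof.* Call these classes *standard*. We use induction on $q$, the case $q=0$ being clear. Let $q\geq1$.

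The map $H^{q-1}(U_y)\to H^q_y$ is surjective. By (3.3) and the induction hypothesis for $U_y$, it suffices to treat a class
$$\partial_{p,y}\big(\kappa_p(f)[a_1]\cdots[a_l]\big). \tag{4.1}$$
Here $p\subset y$ have heights $q-1$ and $q$, the row $f$ is a system of parameters at $p$, $l\ge1$, and $a_i\in R_p^*$.

*Step 1: making the data global.* Clear denominators in $f$. Then apply Lemma 2.1, taking for $\mathfrak a$ the square of the contraction of $(f)R_p$ to $R$. This changes $\kappa_p(f)$ only by a factor $\langle u\rangle$, which can be absorbed into the symbols. So we may assume that $f$ has entries in $R$, and that all minimal primes $p=p_1,\dots,p_k$ of $(f)$ have height $q-1$.

Let $S=R\setminus\bigcup p_j$. For units $a_i$ of $S^{-1}R$ and a point $z\in Y$ of height $q$, put
$$r_z(a_1,\dots,a_l)=\sum_j\partial_{p_j,z}\big(\kappa_{p_j}(f)[a_1]\cdots[a_l]\big).$$
By Lemma 3.1(b), the $j$-th term depends only on the $a_i$ modulo $(f)R_{p_j}$. By the Chinese remainder theorem, choose units of $S^{-1}R$ that are congruent modulo $(f)$ to the given $a_i$ at $p_1$, and to $1$ at the other $p_j$. Then (4.1) has the form $r_y(a_1,\dots,a_l)$.

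We have $[b/b']=(1+\eta[b'])([b]-[b'])$, and multiplication by $\eta$ preserves standard classes. So it suffices to treat $r_y(a_1,\dots,a_l)$ for arbitrary $l\geq1$ and $a_i\in S$.

*Step 2: moving the entries apart.* Choose $N$ with
$$y^NR_y\subset(f)R_y+(a_1\cdots a_l)^2yR_y.$$
Successively choose $a_i'\in a_i+y^N$ outside all $p_j$, and outside all primes $z\ne y$ of height $q$ that contain $(f,a_1'\cdots a_{i-1}')$. These primes $z$ are minimal over that ideal, so they are finite in number and prime avoidance applies.

In $R_y$ we have $a_i'\equiv u_ia_i$ modulo $(f)$, with $u_i\in1+a_1\cdots a_l\,yR_y$. Lemma 3.1(b), Lemma 2.4 and the first formula of (3.4) give $r_y(a)=r_y(a')$. By (3.3),
$$r_y(a')=-\sum_{z\ne y}r_z(a')\quad\text{in the cohomology of }Y.$$
At a point $z\ne y$ of height $q$ containing $(f)$, at most one $a_i'$ is a nonunit. By (2.1) and (3.4), each $r_z(a')$ is therefore zero or standard. ∎

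## 5. The space of elementary paths

Fix $m\ge2$. Put $G=E_m$ if $m\ge3$, and $G=SL_2$ if $m=2$. For a ring $B$, let $B[\Delta^\bullet]$ be the usual simplicial ring, with $B[\Delta^q]=B[t_0,\dots,t_q]/(\sum t_i-1)$.

Let $B[T]$ be a polynomial ring in finitely many variables. Call $g\in SL_m(B[T])$ *admissible* if it lies in $G(B_{\mathfrak p}[T])$ for every prime $\mathfrak p$ of $B$. Define a simplicial set $\mathcal S(B)$ by
$$\mathcal S(B)_q=\{vg:\ v\in B^m,\ g\in SL_m(B[\Delta^q])\text{ admissible}\}\subset B[\Delta^q]^m.$$
Its vertices are all rows over $B$, unimodular or not.

For $m\ge3$ we use two results of Suslin ([Su, §3]; see also [Lam, Ch. VI]). Let $g\in SL_m(B[Y])$ with $g(0)=1$.

* *Local–global principle.* If $g$ is elementary over $B_{\mathfrak p}[Y]$ for every prime $\mathfrak p$, then $g$ is elementary.
* *Dilation.* If $B=B'_s$ and $g$ is elementary, then for large $N$ the matrix $g(s^NY)$ lifts to an element of $E_m(B'[Y])$ that equals $1$ at $Y=0$.

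The definition and the local–global principle give
$$\pi_0\mathcal S(B)=B^m/E_m(B)\qquad\text{if }m\ge3\text{ or }B\text{ is local}. \tag{5.1}$$

**Proposition 5.1.** *There is a sheaf of spaces $\mathcal S$ on $X$ whose space of sections over each affine open $\operatorname{Spec}B$ is equivalent to $\mathcal S(B)$. Its stalk at $x$ is $\mathcal S(\mathcal O_x)$.*

The proof adapts Schlichting's use of extended bundles [Sch, §6], and rests on Quillen's patching argument.

*Proof.* The assertion on stalks is clear, and $\mathcal S(0)$ is a point. For comaximal $s,t\in B$ we show that
$$\mathcal S(B)\to\mathcal S(B_s)\times^h_{\mathcal S(B_{st})}\mathcal S(B_t) \tag{5.2}$$
is an equivalence. This implies Zariski descent on affine opens, by [AHW, proof of Prop. 2.1.3, and Thm. 3.2.5].

Call an isomorphism $P[T]\to P'[T]$ between oriented projective modules of rank $m$ *admissible* if, for every $\mathfrak p$, its matrix in oriented bases of $P_{\mathfrak p}$ and $P'_{\mathfrak p}$ lies in $G(B_{\mathfrak p}[T])$. The bases do not matter, since $SL_m(B_{\mathfrak p})=E_m(B_{\mathfrak p})$. Define two groupoids.

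* $\mathcal V_q(B)$ has as objects the oriented projective $B$-modules $P$ of rank $m$. Its morphisms are the admissible isomorphisms $P[\Delta^q]\to P'[\Delta^q]$.
* $\mathcal W_q(B)$ has as objects the $(P,v)$ with $v\in P$. Its morphisms are the admissible isomorphisms carrying $v$ to $v'$.

The homotopy fibre of $\mathcal W_q(B)\to\mathcal V_q(B)$ over $B^m$ is the set $\mathcal S(B)_q$. Evaluation at a vertex shows that $\pi_0\mathcal V_q(B)$ and $\pi_0\mathcal W_q(B)$ do not depend on $q$.

Realization preserves a degreewise homotopy pullback of simplicial spaces whose $\pi_0$ are constant in $q$ [BF, Thm. B.4]. Hence $\mathcal S(B)$ is the homotopy fibre of $|\mathcal W_\bullet(B)|\to|\mathcal V_\bullet(B)|$. By the same theorem, it suffices to prove the analogue of (5.2) for $\mathcal W_q$ and $\mathcal V_q$ with $q$ fixed. The second is the case $v=0$ of the first.

Full faithfulness is clear, because morphisms are defined by local conditions. For essential surjectivity, write $B[\Delta^q]=B[T]$. Suppose given objects over $B_s$ and $B_t$, and an admissible isomorphism $g$ between them over $B_{st}[T]$. Glue them along $g(0)$ to get $(P,v)$ over $B$. Then $g$ becomes an admissible automorphism of $(P,v)$ over $B_{st}[T]$ with $g(0)=1$. We must factor it into such automorphisms defined over $B_s[T]$ and $B_t[T]$.

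With new variables $U$ and $Y$, put
$$h(Y)=g((U+Y)T)\,g(UT)^{-1},\qquad\text{so that }h(0)=1.$$
We claim that for large $N$, $h(s^NY)$ lifts to an admissible automorphism of $(P,v)$ over $B_t[T,U,Y]$.

First, it lifts to an endomorphism congruent to $1$ modulo $Y$. The errors in the equations $\det h=1$ and $h(v)=v$ are divisible by $Y$ and killed by a power of $s$. They vanish when $N$ is increased.

For $m\geq3$ we must also check admissibility. Cover $\operatorname{Spec}B_t$ by finitely many affine opens on which $P$ is free. On each of them, Suslin's two results give an elementary lift for large $N$. This lift agrees with ours after a further increase of $N$. The claim follows.

The same holds with $s$ and $t$ exchanged. Choose $b\in s^NB$ with $1-b\in t^NB$. Then
$$g(T)=\big(g(T)g(bT)^{-1}\big)\cdot g(bT).$$
The first factor is $h$ at $(U,Y)=(b,1-b)$, so it lifts to $B_s[T]$. The second is $h$ at $(U,Y)=(0,b)$, so it lifts to $B_t[T]$. ∎

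## 6. Extrapolating from rows with a unit entry

Let $A$ be local with infinite residue field, and put $\Lambda=A[\Delta^\bullet]$. The simplicial set $\Lambda$ is contractible. The unimodular rows form one component
$$F=e_1G(\Lambda)\subset\mathcal S(A),$$
which we base at $(1,\dots,1)$.

The simplicial group $G(\Lambda)$ and the stabilizer of $e_1$ are connected. Indeed, in both the vertices are products of matrices $e_{ij}(r)$, joined to $1$ within the group by $e_{ij}(rT)$. Hence $\pi_1G(\Lambda)\to\pi_1F$ is surjective. It follows that $F$ is a simple space: $\pi_1F$ is abelian and acts trivially on all homotopy groups.

Let $M\subset\Lambda^m$ consist of the rows with at least one entry in the constant simplicial set $A^*$. Then $M\subset F$.

If $S\subset D$ and $S'\subset D'$ with $D,D'$ contractible, then $(S\times D')\cup(D\times S')$ is equivalent to the join $S*S'$. So $M$ is equivalent to the join of $m$ copies of $A^*$. It is $(m-2)$-connected, and
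$$\tilde H_{m-1}(M)=H_1(\Lambda,A^*)^{\otimes m}=I^{\otimes m},$$
with tensor products over $\mathbb Z$. By the Hurewicz theorem, the inclusion $M\subset F$ induces a homomorphism
$$\rho:I^{\otimes m}\to\pi_{m-1}F.$$
For $m=2$ this uses that $\pi_1F$ is abelian.

The next statement is modelled on the Steinberg relation of Hu–Kriz and Morel in $\mathbb A^1$-homotopy theory. We need it over arbitrary $A$, and prove it by explicit paths.

**Proposition 6.1.** *The map $\rho$ factors through $K_m^{MW}(A)$.*

*Proof.* We check the relations in (S). A diagonal matrix with entries $u_i$ preserves $M$, and acts on $I^{\otimes m}$ by $\langle u_1\rangle\otimes\dots\otimes\langle u_m\rangle$. If its determinant is $1$, it acts on $F$ by a map homotopic to the identity. Since $F$ is simple, $\rho$ factors through the tensor power over $\mathbb Z[A^*]$.

Put $N=e_1E_2(\Lambda)\subset\Lambda^2$. It is connected. It is stable under $GL_2(A)$, which is generated by $E_2(A)$ and the matrices $\operatorname{diag}(1,u)$. We claim that
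$$[a]\otimes[b]\ \text{ maps to zero in }H_1(N)\quad\text{whenever }a,b\in A^*\text{ and }a+b=1. \tag{6.1}$$

Write $v\to w$ for the straight edge $(1-T)v+Tw$. Let $u,v$ be a basis of $A^2$. We use two kinds of null loops in $N$.

(i) The line $v+\Lambda u$ lies in $N$ and is contractible. So every loop in it is null.

(ii) For $r\in A$, the triangle $u\to v\to v+ru\to u$ is null. To see this, consider the map $\Lambda^2\to N$ given by $(x,y)\mapsto(1+xy)u+xv$. It lands in $N$ because $(1+xy,x)=e_1e_{12}(x)e_{21}(y)$. It sends the loop
$$(0,-1)\to(1,-1)\to(1,r-1)\to(0,r-1)\to(0,-1)$$
to the triangle followed by a constant edge, and $\Lambda^2$ is contractible.

Up to sign, $[a]\otimes[b]$ is represented by the rectangle
$$(1,1)\to(a,1)\to(a,b)\to(1,b)\to(1,1).$$
By (i), we may route its four sides through $e_2$, $ae_1$, $be_2$, $e_1$ respectively. By (ii), we may then cut off the four corners. This leaves the loop
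$$e_1\to e_2\to ae_1\to be_2\to e_1.$$
Join its vertices to $w=ae_1+be_2$. The triangle $(e_1,e_2,w)$ is of type (i), because $a+b=1$. The triangles $(e_2,ae_1,w)$, $(ae_1,be_2,w)$ and $(e_1,be_2,w)$ are of type (ii). This proves (6.1). Applying diagonal matrices gives the same conclusion for $\langle u\rangle[a]\otimes[b]$, $u\in A^*$. This finishes the case $m=2$.

Let $m\geq3$, and fix positions $i,i+1$. Let $M'\subset\Lambda^m$ consist of the rows for which either the entries in these two positions form an element of $N$, or some other entry lies in $A^*$. Then $M\subset M'\subset F$, and $M'$ is equivalent to the join of $N$ with $m-2$ copies of $A^*$. So $M'$ is $(m-2)$-connected, and
$$\pi_{m-1}M'=I^{\otimes(i-1)}\otimes H_1(N)\otimes I^{\otimes(m-i-1)}.$$
By (6.1), the Steinberg relations in positions $i,i+1$ already hold in this group. ∎

We now pass to sheaves on $X$. Let $\mathcal F\to\mathcal S$ be the $(m-2)$-connected cover at the base point $(1,\dots,1)$. Let $\pi$ be its $(m-1)$-st homotopy sheaf, which is abelian. Let
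$$k:\mathcal F\to K(\pi,m-1)$$
be the first Postnikov stage.

The spaces $M$ are the stalks of a simplicial sheaf $\mathcal M$, consisting of the rows that locally have an entry in $\mathcal O^*$. It is $(m-2)$-connected, so the pointed map $\mathcal M\to\mathcal S$ lifts canonically to $\mathcal F$. By Proposition 6.1, applied on stalks, we obtain a homomorphism of sheaves $\rho:\mathcal K_m\to\pi$.

Let $Y'\subset X$ be open, or a punctured local spectrum. A unimodular row $a$ on $Y'$ is a section of $\mathcal M|_{Y'}$. It therefore gives a section $\tilde a$ of $\mathcal F|_{Y'}$.

**Lemma 6.2.** *We have $k(\tilde a)=\pm\rho_*\gamma(a)$ in $H^{m-1}(Y',\pi)$.*

*Proof.* Cover $\mathcal M$ by the subsheaves $\mathcal M_i$ on which the $i$-th entry lies in $\mathcal O^*$. For nonempty $S\subset\{1,\dots,m\}$, the projection $\bigcap_{i\in S}\mathcal M_i\to(\mathcal O^*)^S$ is an equivalence. So the Mayer–Vietoris resolution identifies the chains of $\mathcal M$ with the complex
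$$C_j=\bigoplus_{|S|=j+1}\mathbb Z[(\mathcal O^*)^S],\qquad0\le j\le m-1.$$
Its top homology is $\mathcal I^{\otimes m}\subset C_{m-1}$, where $\mathcal I$ is the sheaf of augmentation ideals.

The assignment $(u_1,\dots,u_m)\mapsto[u_1]\otimes\dots\otimes[u_m]$ defines a chain map $C\to\mathcal I^{\otimes m}[m-1]$. It vanishes on the base point and is the identity on top homology. A reduced cohomology class of degree $m-1$ on an $(m-2)$-connected sheaf is determined by its effect on the homology sheaf of that degree. Hence this chain map, followed by $\rho$, represents $k|_{\mathcal M}$.

The section $a$ maps $D(a_i)$ into $\mathcal M_i$. So it induces a map from the Čech resolution of $\mathbb Z_{Y'}$ to $C$. The resulting Čech cocycle is $\rho([a_1]\cdots[a_m])$. ∎

We use two standard facts about sheaves of spaces on a Noetherian scheme of dimension $\le d$.

* A sheaf with $(d-1)$-connected stalks has a global section. If its stalks are $d$-connected, any two global sections are homotopic [Lu, §§7.2.1 and 7.2.4].
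* The space of sections over $U_y$ is the filtered colimit of the spaces of sections over $V\setminus\{y\}$, where $V$ runs through the open neighbourhoods of the closed point $y$. This holds because filtered colimits preserve the Mayer–Vietoris property.

**Proposition 6.3 (extrapolation).** *Let $Y\subset X$ be open of dimension $\le m$, and let $\beta\in H^{m-1}(Y,\mathcal K_m)$. There is a section $\sigma$ of $\mathcal S$ over $Y$, with all germs in the unimodular component, that has the following property.*

*Let $Y'\subset Y$ be open or a punctured local spectrum, with $\dim Y'\le m-1$. If $a$ is a unimodular row on $Y'$ with $\gamma(a)=\beta|_{Y'}$, then $\sigma|_{Y'}$ is homotopic to $a$.*

*Proof.* Represent $\pm\rho_*\beta$, with the sign of Lemma 6.2, by a section of $K(\pi,m-1)$ over $Y$. The homotopy fibre $\mathcal H$ of $k$ over this section has $(m-1)$-connected stalks. So $\mathcal H$ has a section over $Y$. Let $\sigma$ be its image in $\mathcal S$.

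By Lemma 6.2, $\tilde a$ lifts to a section of $\mathcal H|_{Y'}$. Since $\dim Y'\leq m-1$, any two sections of $\mathcal H|_{Y'}$ are homotopic. ∎

## 7. Proofs of Theorems A and B

From now on $\dim R=n\ge2$.

**Proposition 7.1.** *If $\theta(J,\omega)=0$, then $(J,\omega)$ is a complete intersection.*

*Proof.* Let $Z=V(J)$, a finite set of closed points, and lift $\omega$ to a row $a\in R^n$. Consider the exact sequence
$$H^{n-1}(X\setminus Z,\mathcal K_n)\to\bigoplus_{z\in Z}H_z^n(\mathcal K_n)\to H^n(X,\mathcal K_n).$$
By hypothesis the element $(\kappa_z(a))_z$ comes from the left-hand group. Since $n\ge2$, each boundary map $H^{n-1}(U_z,\mathcal K_n)\to H^n_z(\mathcal K_n)$ is an isomorphism. By (3.1), there is therefore a class $\beta\in H^{n-1}(X\setminus Z,\mathcal K_n)$ with
$$\beta|_{U_z}=\gamma(a|_{U_z})\qquad\text{for all }z\in Z.$$

Apply Proposition 6.3 with $m=n$ and $Y=X\setminus Z$. Since $\dim U_z=n-1$, the resulting section $\sigma$ is homotopic to $a$ on each $U_z$. This homotopy spreads out to $V_z\setminus\{z\}$, for some open $V_z$ with $V_z\cap Z=\{z\}$.

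Glue $\sigma$ to the sections $a|_{V_z}$, one point at a time. At each step the overlap is exactly $V_z\setminus\{z\}$, so no further compatibility is needed. We obtain a global section of $\mathcal S$. By Proposition 5.1 it is homotopic to a row $b\in R^n$.

Now take stalks and use (5.1). The row $b$ is unimodular outside $Z$. For each $z\in Z$ we have $b=ag_z$ with $g_z\in E_n(R_z)$. Hence $b$ generates $J$, and it induces $\omega$ up to $SL_n(R/J)$. ∎

**Proof of Theorem A.** By Lemma 2.2, every element of $E^n(R)$ is the class of a single pair. So $\theta$ is injective by Proposition 7.1.

By Proposition 4.1, $H^n(X,\mathcal K_n)$ is generated by the classes $\langle u\rangle\kappa_y(f)=\kappa_y(uf_1,f_2,\dots,f_n)$. Each is the image of a $y$-primary pair. So $\theta$ is surjective. ∎

**Proof of Theorem B.** By Lemma 3.1(a), $\gamma$ is defined on orbits. Suppose $\gamma(a)=\gamma(b)$. Proposition 6.3, with $m=n+1$ and $Y=Y'=X$, shows that $a$ and $b$ are homotopic sections of $\mathcal S$. By Proposition 5.1 and (5.1), they lie in one $E_{n+1}(R)$-orbit. So $\gamma$ is injective.

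The group law of [vdK1] has the following description [vdK2, §3]. Any two orbits have representatives $(x,f)$ and $(1-x,f)$ with $f\in R^n$, and their sum is the orbit of $(x(1-x),f)$. Adding multiples of $x(1-x)$ to the entries of $f$ changes none of these orbits. By Lemma 2.1, we may thus assume that all points of $V(f)$ have height $n$. For any $w\in R$ invertible on $V(f)$, formula (3.2) then reads
$$\gamma(f,w)=\pm\sum_{y\in V(f)}\kappa_y(f)[w]. \tag{7.1}$$
Moving $w$ to the first position multiplies this by a fixed unit. Since $[x(1-x)]=[x]+[1-x]$, the map $\gamma$ is additive.

By Proposition 4.1, it remains to realize each class $\kappa_y(f)[u]$ with $u\in R_y^*$. As in Step 1 of that proof, we may assume that $f\in R^n$ generates an ideal of height $n$. Then $R/(f)$ is Artinian. Choose $w\in R$ congruent modulo $(f)$ to $u$ at $y$, and to $1$ at the other points of $V(f)$. By (7.1) and Lemma 3.1(b), $\gamma(f,w)=\pm\kappa_y(f)[u]$. ∎

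If $f$ generates an ideal $J$ of height $n$ and $(f,w)$ is unimodular, then (7.1) gives
$$\eta\,\gamma(f,w)=\pm\,\theta\big((J,(f_1,\dots,f_{n-1},wf_n))-(J,f)\big). \tag{7.2}$$
The pair $(J,f)$ is zero in $E^n(R)$. So, in top codimension, the homomorphism constructed in [vdK3] is multiplication by $\pm\eta$.

## 8. Proof of Theorem C

(a) The functor $H^n(X,-)$ is right exact. So there is an exact sequence
$$H^n(X,\mathcal K_{n+1})\xrightarrow{\ \eta\ }H^n(X,\mathcal K_n)\to H^n(X,\mathcal K_n^M)\to0. \tag{8.1}$$
By Proposition 4.1, the image of $\eta$ is generated by the classes $(\langle u\rangle-1)\kappa_y(f)$. Two minimal generating rows of an ideal of $R_y$ differ by an invertible matrix. So by Lemma 3.1(b) these classes are exactly the images of the differences $(J,\omega')-(J,\omega)$ with $J$ primary. Now apply Theorem A.

(b) Recall the definition from [LW]. A *Cartier curve* is a purely one-dimensional closed subscheme $C\subset X$ such that $C\cap\Sigma$ is finite and $C$ is defined by a regular sequence at each point of $C\cap\Sigma$. The group $CH_0(X,\Sigma)$ is the group of zero-cycles on $X\setminus\Sigma$, modulo the cycles $\operatorname{div}_C(g)$. Here $C$ is a Cartier curve, and $g$ is a rational function on $C$ that is a unit at the generic points of $C$ and at the points of $C\cap\Sigma$.

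*The cycle map.* On $X\setminus\Sigma$, the Gersten complex resolves $\mathcal K_j^M$ [Ker]. For $p\notin\Sigma$ of height $i$, this identifies $H^i_p(\mathcal K_j^M)$ with $K^M_{j-i}(k(p))$. It identifies the maps $\partial_{p,y}$ with the usual residue maps, up to sign. With signs suitably normalized, the image of $\kappa_p(f)$ in $H_p^i(\mathcal K^M_i)=\mathbb Z$ is
$$\kappa_p(f)=\operatorname{length}\big(R_p/(f)\big). \tag{8.2}$$
This follows by induction on $i$ from (3.4), since the order of a parameter $g$ in a one-dimensional Cohen–Macaulay local ring $A$ is the length of $A/gA$.

Define $\operatorname{cyc}(y)$ to be the image of $1\in H_y^n(\mathcal K^M_n)=\mathbb Z$ in $H^n(X,\mathcal K_n^M)$. Given $(C,g)$, let $\xi\in\bigoplus_p k(p)^*$ have component $g^{\operatorname{length}\mathcal O_{C,p}}$ at each generic point $p$ of $C$. Outside $\Sigma$, its boundary in (3.3) is $\pm\operatorname{div}_C(g)$.

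At $y\in C\cap\Sigma$, let $f$ be a regular sequence defining $C$, and lift $g$ to $u\in R_y^*$. By (8.2), the components of $\xi$ at the points $p\subset y$ are $\pm\kappa_p(f)[u]$. So the boundary at $y$ is zero by (3.4). Hence $\operatorname{cyc}$ is defined on $CH_0(X,\Sigma)$.

*Surjectivity.* Call a pair $(J,\omega)$ *good* if $V(J)\cap\Sigma=\emptyset$, and let $|J|$ be the cycle of $R/J$. By (8.2), $\operatorname{cyc}|J|$ is the image of $\theta(J,\omega)$. Good pairs generate $E^n(R)$ by Lemma 2.2. So $\operatorname{cyc}$ is surjective by (a).

*Good complete intersections have class zero.* Let $J=(f_1,\dots,f_n)$ be good. Since $X$ is reduced, its non-Cohen–Macaulay locus is a closed subset of $\Sigma$ of dimension $\le n-2$. Apply Lemma 2.1 to $f_1,\dots,f_{n-1}$, with $\mathfrak a=(f_n)$, for this locus, for $\Sigma$, and for $X$. Then $C=V(f_1,\dots,f_{n-1})$ is a curve in the Cohen–Macaulay locus that meets $\Sigma$ in a finite set. So it is a Cartier curve, and $|J|=\operatorname{div}_C(f_n)$.

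*Injectivity.* Suppose $\operatorname{cyc}(z)=0$. Choose an integer combination $\zeta$ of good pairs whose cycle is $z$. By (8.1) and Theorem B, $\theta(\zeta)=\eta\gamma(f,w)$ for some unimodular row $(f,w)$.

By Lemma 2.1 with $\mathfrak a=(w)$, we may assume that $f$ defines a good pair. The difference of pairs in (7.2) has cycle zero. Subtracting it from $\zeta$, with the appropriate sign, we arrange that $\theta(\zeta)=0$.

By Lemma 2.2 and the preceding paragraph, we may replace $\zeta$ by a single good pair, without changing $\theta(\zeta)$ or the class of its cycle. This pair is a complete intersection by Proposition 7.1. Hence $z=0$ in $CH_0(X,\Sigma)$. ∎

## 9. Proof of Theorem D

Call $\varphi\in P^*$ *generic* if all its zeros have height $n$. Generic sections exist by the Eisenbud–Evans theorem (see [BS2, §2]). The coordinates of $\varphi$ in oriented local bases define a pair $(\varphi(P),\omega_\varphi)$. Its image under $\theta$ is
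$$e(\varphi)=\sum_{\varphi(y)=0}\kappa_y(\varphi).$$

Call generic sections $\varphi,\psi$ *adjacent* if they have no common zero and are linearly independent at every point of height $<n-1$.

**Lemma 9.1.** *Any two generic sections $\varphi,\psi$ are adjacent to a common generic section $\chi$.*

*Proof.* Let $Z$ be the finite set of points where $\varphi$ or $\psi$ vanishes. We need two conditions:

* $\chi(x)\ne0$ if $x\in Z$ or $\operatorname{ht}x<n$;
* $\chi(x)$ is a multiple of neither $\varphi(x)$ nor $\psi(x)$ if $\operatorname{ht}x<n-1$.

By Noetherian induction, we satisfy them at all points of each closed set $W\supset Z$. For $W=Z$, use the Chinese remainder theorem.

Otherwise choose $w\in W\setminus Z$. Choose $e_1,\dots,e_n\in P^*$ forming a basis at $w$, such that $e_1,\dots,e_{n-1}$ is a basis at $w$ of both $P^*/R\varphi$ and $P^*/R\psi$. These properties hold on some neighbourhood $D(s)$ of $w$ that misses $Z$. By induction, choose $\chi$ satisfying the conditions on $W\cap V(s)$. Adding $s\sum\lambda_ie_i$ does not change its values there.

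Choose the $\lambda_i\in R$ in the order $\lambda_n,\lambda_1,\dots,\lambda_{n-1}$. In each of the three modules $P^*$, $P^*/R\varphi$, $P^*/R\psi$, the choice of $\lambda_i$ fixes the $i$-th coordinate of $\chi$, if there is one. Require this coordinate to be nonzero at the generic points of the locus in $W\cap D(s)$ where the previously fixed coordinates in that module vanish.

This excludes finitely many cosets of prime ideals. These ideals have infinite index in $R$, and by B. H. Neumann's lemma finitely many cosets of subgroups of infinite index cannot cover a group. So the choices are possible. The three resulting zero loci in $W\cap D(s)$ have heights at least $n$, $n-1$, $n-1$, as required. ∎

**Lemma 9.2.** *If $\varphi$ and $\psi$ are adjacent, then $e(\varphi)=e(\psi)$.*

*Proof.* The locus $C=\{\varphi\wedge\psi=0\}$ is locally defined by $n-1$ equations, so its generic points $p$ have height exactly $n-1$. At such a point choose an oriented basis of $P_p^*$ with $e_n=\psi$, and write
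$$\varphi=\sum_{i<n}f_ie_i+ge_n.$$
Then $f$ is a system of parameters and $g$ is a unit. Put $\xi_p(\varphi,\psi)=\kappa_p(f)[g]$. By Lemma 3.1(b), this does not depend on the basis.

Put $h=g^{-1}$. In the oriented basis $he_1,e_2,\dots,e_{n-1},\varphi$, the section $\psi$ has coordinates $(-f_1,-hf_2,\dots,-hf_{n-1},h)$. By (2.1),
$$\xi_p(\psi,\varphi)=\langle-1\rangle\langle-h\rangle^{n-2}\kappa_p(f)[h]=\langle-1\rangle\kappa_p(f)[h]=-\langle-g\rangle\kappa_p(f)[g]=-\xi_p(\varphi,\psi).$$

We compute the boundary of $(\xi_p(\varphi,\psi))_p$ at a point $y\in C$ of height $n$. If $\psi(y)\ne0$, choose the basis over $R_y$. By (3.4), the boundary is $\pm\kappa_y(\varphi)$ if $\varphi(y)=0$, and is zero otherwise. If $\psi(y)=0$, then $\varphi(y)\neq0$, and the displayed identity shows that the boundary is $\mp\kappa_y(\psi)$. The lemma now follows from (3.3). ∎

By Lemmas 9.1 and 9.2 and Theorem A, the class of $(\varphi(P),\omega_\varphi)$ in $E^n(R)$ does not depend on $\varphi$. If $P$ has a free summand of rank one, we may take $\varphi$ surjective, so the class is zero.

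Conversely, suppose the class is zero. Then $(\varphi(P),\omega_\varphi)$ is a complete intersection by Proposition 7.1. We apply the subtraction principle of Bhatwadekar and Sridharan ([BS2, Cor. 3.4]; see also [Kes, Ch. 3]). It states that, over any Noetherian ring of dimension $n\ge2$, an oriented projective module of rank $n$ has a unimodular element if it surjects onto a height $n$ ideal whose induced orientation lifts to $n$ generators. This completes the proof of Theorem D. ∎
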